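\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\title{Algebraic relations among central Rankin--Selberg $L$-values along the powers of a Hecke character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an imaginary quadratic field, $\varphi$ an unramified anticyclotomic Hecke character of $M$ of infinite order, and $f_1,\dots,f_r$ distinct newforms with trivial character satisfying the Heegner hypothesis. Luo and Ramakrishnan showed that a newform is determined by a full family of twisted central values. We prove that in the family of twists by $\varphi^n$ every infinite subfamily determines it. More generally, a non-zero polynomial with complex coefficients vanishes at the point $(n,L(\frac12,f_1,\varphi^n),\dots,L(\frac12,f_r,\varphi^n))$ for only finitely many $n\geq0$, and the number of these $n$ is bounded in terms of its degree. The proof combines an exact $p$-adic interpolation of Taylor coefficients of modular forms at a prime ramified in $M$ with Kummer congruences at split primes.
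\end{abstract}
\maketitle

\section{Introduction}

Let $M\subset\C$ be an imaginary quadratic field with ring of integers $R$ and discriminant $D$. By a newform we mean a normalized cuspidal newform $f=\sum a(j,f)e^{2\pi ij\tau}$ of even weight $k\geq2$, level $\Gamma_0(N)$ and trivial character. All our newforms are subject to the condition
\[ \tag{Heeg} \text{every prime factor of }N\text{ splits in }M. \]
Let $\mathfrak{X}$ be the group of homomorphisms $\chi$ from the fractional ideals of $M$ to $\C^\times$ such that $\chi(\alpha R)=(\alpha/\bar\alpha)^{\kappa}$ for an integer $\kappa$, called the type of $\chi$. These are the unramified anticyclotomic Hecke characters of $M$. They are unitary and have algebraic values. Write $\pi_f$ for the unitary automorphic representation attached to $f$, $\hat\pi_f$ for its base change to $M$, and $L(s,f,\chi)$ for the finite part of $L(s,\hat\pi_f\otimes\chi)$. When $\kappa\geq k/2$ the sign of the functional equation is $+1$.

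Fix $\varphi\in\mathfrak{X}$ of type $e>0$. The aim of this paper is to decide which algebraic relations among the numbers $L(\frac12,f,\chi\varphi^n)$ can hold for infinitely many $n$. The simplest instance is the question whether two different newforms can have proportional central values along some infinite set of twists, however sparse. We show that no relation holds infinitely often. If $(f_1,\chi_1),\dots,(f_r,\chi_r)$ are distinct pairs and $P\in\C[X_0,\dots,X_r]$ is non-zero, then
\begin{equation}\label{eq:intro}
P\bigl(n,L(\tfrac12,f_1,\chi_1\varphi^n),\dots,L(\tfrac12,f_r,\chi_r\varphi^n)\bigr)=0
\end{equation}
has finitely many solutions $n\geq0$. For given pairs and $\varphi$, their number is bounded in terms of $\deg P$ (see the Main Theorem in Section \ref{sec:main}). There is no condition on $M$, and the weights and levels of the $f_i$ may differ.

We sketch the argument. By the formula of Waldspurger, $L(\frac12,f,\chi)$ is essentially the squared absolute value of a sum of Taylor coefficients of $f$ at CM points. At a prime $q=\fq\bar\fq$ split in $M$, these sums are moments of the measures given by Serre--Tate expansions, once they are multiplied by an Euler factor which is a polynomial in $\varphi(\fq)^n$. Since $\varphi(\fq)$ is not a $\fq$-adic unit, this factor is not analytic in $n$, and so the method of Skolem does not apply to \eqref{eq:intro} at $q$. We use the Euler factor for another purpose. If \eqref{eq:intro} holds on a whole arithmetic progression, a $q$-adic limit gives a second relation, in which each monomial has acquired its own Euler factor. For suitable $q$ one can then eliminate a monomial, and this leads to a contradiction.

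To pass from infinitely many $n$ to a progression we use a prime $p$ \emph{ramified} in $M$. The two eigenlines of complex multiplication in de Rham cohomology are then at $p$-adic distance $|\sqrt D|_p$ from each other. Both lie in one disc on which the period map of the deformation space is invertible. It follows that the $m$-th Taylor coefficient of any modular form of level prime to $p$ is, up to a power of a period, a locally analytic function of $m$, with no Euler factor (Proposition \ref{prop:taylor}). The period is transcendental, so an isomorphism $\C\cong\C_p$ can be chosen to make it a unit. The idea of choosing the embedding in this way is due to Lech \cite{Le}.

Luo and Ramakrishnan \cite{LR} proved that two newforms coincide if their central values are proportional throughout a family of quadratic or cyclotomic twists. There are many extensions, for instance that of Chinta and Diaconu \cite{CD} to $\mathrm{GL}(3)$. These results come from averages over the family. For cyclotomic twists, Galois conjugation spreads a relation at one character over a large orbit, and this underlies the work of Blomer, Burungale, Michel and Min \cite{BBMM} on generation of Hecke fields by individual values. The orbits of the $\varphi^n$ have bounded size, so that device is not available here.

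The case $P=X_1$ of our result is non-vanishing in the weight aspect, and we claim no novelty for it. For Hecke $L$-functions it goes back to Greenberg \cite{Gr}. For $L(\frac12,f,\chi)$ it follows, under mild hypotheses, from the theorem of Hsieh \cite{Hs} on the $p$-adic $L$-function of Bertolini, Darmon and Prasanna \cite{BDP} and Brako\v{c}evi\'c \cite{Br}. We give a short proof in Section \ref{sec:nonvan} to avoid extra hypotheses. The substance of \eqref{eq:intro} lies in homogeneous relations between several $L$-values, for which we know of no earlier finiteness result. At split primes we use only the measures of \cite{Br} and their Euler factors, which rest on the work of Katz \cite{Ka78}.

At non-split primes, $p$-adic $L$-functions were constructed by Kriz \cite{Kr} and by Andreatta and Iovita \cite{AI}. The first has an approximate interpolation property. The second, for odd $p$, interpolates values at characters whose conductor is sufficiently divisible by $p$. We need exact interpolation at unramified characters, including $p=2$, and we prove it directly. The arithmetic of Taylor coefficients at CM points has also been studied by O'Sullivan and Risager \cite{OR} and by Larson and Smith \cite{LS}. Our interpolation adds to this a theorem of Skolem--Mahler--Lech type for forms which need not be eigenforms (Corollary \ref{cor:sml}).

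\tableofcontents

\section{Modular forms on lattices and toric periods}

\subsection{Taylor coefficients}
We regard a modular form $f$ of weight $k$ as a function of points $x$, each consisting of a lattice $L\subset\C$ and a level structure on $\C/L$, with $f(\lambda x)=\lambda^{-k}f(x)$ for $\lambda\in\C^\times$. For $\Gamma_0(N)$ the level structure is a cyclic subgroup of order $N$, and $f(\tau)=f(\Z+\Z\tau,\langle1/N\rangle)$. Orientation preserving $\RR$-linear automorphisms of $\C$ act on points. Each of them is a complex multiple of one of the maps
\[ g_w(z)=z-w\bar z,\qquad |w|<1. \]
The Taylor coefficients of $f$ at $x$ are defined by
\[ f(g_wx)=\sum_{m\geq0}c_m(f,x)w^m. \]
Since $g_w\lambda=\lambda g_{w\bar\lambda/\lambda}$, we have
\begin{equation}\label{eq:homog}
c_m(f,\lambda x)=\lambda^{-k}(\bar\lambda/\lambda)^mc_m(f,x).
\end{equation}
At the point attached to $\tau$ we have $f(g_wx)=(1-w)^{-k}f\bigl(\frac{\tau-w\bar\tau}{1-w}\bigr)$. The classical expansion of this function (see \cite{OR}, \cite{Za}) gives
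\begin{equation}\label{eq:maass}
m!\,c_m(f,x)=(-4\pi\,\vol(L))^m\,\delta_k^mf(x).
\end{equation}
Here $\vol(L)$ is the area of $\C/L$, and $\delta_k^m$ is the $m$-th iterate of the Maass--Shimura operator $\frac1{2\pi i}\bigl(\frac{\partial}{\partial\tau}+\frac{k}{\tau-\bar\tau}\bigr)$.

\subsection{CM points and the formula of Waldspurger}
Let $f$ be a newform. By (Heeg) there is an ideal $\fN$ with $R/\fN\cong\Z/N\Z$. For a fractional ideal $\fa$ put $x(\fa)=(\fa,\fN^{-1}\fa/\fa)$. For $\chi\in\mathfrak{X}$ of type $k/2+m$ with $m\geq0$, put
\[ T(f,\chi)=\sum_{\fa}\chi(\fa)\,\Nm(\fa)^{k/2}\,c_m(f,x(\fa)), \]
where $\fa$ runs over representatives of the ideal classes. By \eqref{eq:homog}, each term depends only on the class of $\fa$. Let $T'(f,\chi)$ be the same sum formed with $\bar\fN$. The Fourier coefficients of $f$ are real and $\chi(\bar\fa)=\overline{\chi(\fa)}$, so $T'(f,\chi)=\overline{T(f,\chi)}$. Whatever we prove about $T$ applies equally to $T'$.

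\begin{lemma}\label{lem:wald}
For $\chi$ of type $k/2+m$ with $m\geq0$, we have
\[ (m+1)(m+2)\cdots(m+k-1)\,L(\tfrac12,f,\chi)=C_f(\chi)\,T(f,\chi)\,T'(f,\chi), \]
where $C_f(\chi)\neq0$ depends on $\chi$ only through the signs $\chi(\mathfrak{l})$ for $\mathfrak{l}\mid D$.
\end{lemma}
\begin{proof}
For odd $D$ an explicit version is \cite[Theorem 5.1]{BDP}. In general, let $\Phi=\otimes\Phi_v\in\pi_f$ be the adelic form of $x\mapsto\vol(L)^{k/2}c_m(f,x)$. It is a new vector at each finite place and has weight $k+2m$ at infinity. Its integral against $\chi$ over $M_{\mathbb{A}}^\times/M^\times\mathbb{A}^\times$ is a fixed multiple of $T(f,\chi)$. Waldspurger's formula \cite[Proposition 7]{Wa} states that
\[ \frac{|T(f,\chi)|^2}{\langle\Phi,\Phi\rangle}=C_0\,L(\tfrac12,f,\chi)\,I_\infty\prod_{l\mid ND}\frac{I_l}{L_l(\frac12,f,\chi)},\qquad
I_v=\int_{M_v^\times/\Q_v^\times}\frac{\langle t\Phi_v,\Phi_v\rangle}{\langle\Phi_v,\Phi_v\rangle}\chi_v(t)\,dt, \]
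with $C_0\neq0$ independent of $\chi$.

The integrand of $I_\infty$ is $1$. For $l\mid N$ the torus is split. Then $I_l$ is a fixed non-zero multiple of the squared absolute value of the zeta integral of the new vector, hence of $L_l(\frac12,f,\chi)$. For $l\mid D$, with $lR=\mathfrak{l}^2$, the integral $I_l$ is a fixed non-zero multiple of
\[ 1+\chi(\mathfrak{l})\,a(l,f)\,l^{1-k/2}/(l+1), \]
which is non-zero by Deligne's bound. The factor $L_l$ also depends only on $\chi(\mathfrak{l})=\pm1$.

Finally, the squared Petersson norm of $\delta_k^mf$ is $(4\pi)^{-2m}m!\,(m+k-1)!/(k-1)!$ times that of $f$. By \eqref{eq:maass}, $\langle\Phi,\Phi\rangle$ is therefore a fixed multiple of $(m+k-1)!/m!$.
\end{proof}

\section{Deformation space at a ramified prime}\label{sec:ram}

In this section we fix a prime $p\mid D$ and an embedding $\bar\Q\hookrightarrow\C_p$. We identify $\C$ with $\C_p$ by an arbitrary isomorphism $\iota$ extending this embedding, and absolute values are $p$-adic. Put $\rho_0=p^{-1/(p-1)}$. Since $4\mid D$ when $p=2$, we have in all cases
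\begin{equation}\label{eq:close}
|\sqrt D|\leq\rho_0.
\end{equation}

\subsection{Interlude on $p$-adic analytic sequences}
Call a sequence $s(n)\in\C_p$, $n\geq0$, \emph{piecewise analytic} if there is a modulus $h\geq1$ such that, for each $0\leq n_0<h$, the map $j\mapsto s(n_0+hj)$ is given by an element of the Tate algebra $\C_p\langle X\rangle$. The modulus may be replaced by any multiple. We use the following facts.
\begin{itemize}
\item[(A1)] Piecewise analytic sequences form a ring, stable under the substitutions $n\mapsto n_0+en$ with $n_0\geq0$ and $e\geq1$. It contains polynomials and periodic sequences. It contains $\alpha^n$ whenever $|\alpha|=1$, because $|\alpha^h-1|<\rho_0$ for some $h$.
\item[(A2)] If $|b_j|\leq C\theta^j$ with $\theta<1$, then $\sum_jb_j\binom nj$ is piecewise analytic (Amice \cite{Am}).
\item[(A3)] A piecewise analytic sequence is bounded, and $s(n+j!)\to s(n)$ as $j\to\infty$.
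\item[(A4)] An element of $\C_p\langle X\rangle$ of norm $1$ has at most as many zeros in $\Z_p$ as the degree of its reduction (Strassman's theorem).
\end{itemize}

\subsection{The two eigenlines of complex multiplication}
The curve $\C/R$ has a model with good reduction over the valuation ring of $\bar\Q$ determined by our embedding. Choose $\Omega,\Omega'\in\C^\times$ such that $\Omega\,dz$ and $\Omega'\,d\bar z$ are primitive vectors in the de Rham cohomology of this model. This is possible because $dz$ and $d\bar z$ span the two eigenlines of $R$. Put
\[ \gamma=\Omega/\Omega'. \]
This number does not depend on the extension $\iota$. The cup product of the two classes is algebraic, so $\Omega\Omega'\in\bar\Q^\times\pi$ and $\gamma\in\bar\Q^\times\Omega^2/\pi$. By Chudnovsky's theorem \cite{Ch}, $\pi$ and a non-zero period of a CM elliptic curve over $\bar\Q$ are algebraically independent. Thus $\gamma$ is transcendental, and consequently
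\begin{equation}\label{eq:iota}
\text{one can choose $\iota$ with $|\gamma|=1$, and one can choose $\iota$ with $|\gamma|<1$.}
\end{equation}

Let $L\subset M$ be a lattice with $L\otimes\Z_p=R\otimes\Z_p$. Let $E$ be the model of $\C/L$ over the integers of $\C_p$, and $\bar E$ its reduction, which is supersingular. The identity of $\C$ induces a prime-to-$p$ quasi-isogeny between $\C/L$ and $\C/R$. Hence $\Omega\,dz$ and $\Omega'\,d\bar z$ are primitive in $H^1_{\mathrm{dR}}(E)$ as well.

\begin{lemma}\label{lem:lines}
Let $(\omega,\eta)$ be an integral basis of $H^1_{\mathrm{dR}}(E)$ with $\omega$ an invariant differential. Then
\[ dz=\lambda\omega,\qquad d\bar z=\lambda'(\omega+\varepsilon\eta),\qquad\text{with }\ |\varepsilon|=|\sqrt D|\ \text{ and }\ |\lambda'/\lambda|=|\gamma|. \]
\end{lemma}
\begin{proof}
Choose $\varpi\in R$ which is a uniformizer of $R\otimes\Z_p$. Then $|\varpi-\bar\varpi|=|\sqrt D|$. We have $\varpi^*\omega=\varpi\omega$ and $\varpi^*\eta=\bar\varpi\eta+b\omega$ with $b$ integral.

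If $b$ were not a unit, $\varpi$ would act as zero on $H^1_{\mathrm{dR}}(\bar E)=H^1_{\mathrm{cris}}(\bar E)/p$. Its determinant on $H^1_{\mathrm{cris}}(\bar E)$ would then be divisible by $p^2$. But this determinant is $\Nm(\varpi)$, which is exactly divisible by $p$. So $b$ is a unit.

With $\varepsilon=(\bar\varpi-\varpi)/b$, the class $\omega+\varepsilon\eta$ is a primitive eigenvector with eigenvalue $\bar\varpi$. It follows that $|\lambda|=|\Omega|^{-1}$ and $|\lambda'|=|\Omega'|^{-1}$.
\end{proof}

\subsection{The period coordinate}
Let $W$ be the ring of Witt vectors of $\bar{\mathbb{F}}_p$. The universal deformation of $\bar E$ is defined over $W[[u]]$, and $E$ is its fiber at some $u_0$ with $|u_0|<1$. Let $H$ be its first de Rham cohomology and $\boldsymbol\omega$ a basis of the Hodge line. Let $\nabla$ denote the Gauss--Manin derivative along $d/du$. By the Kodaira--Spencer isomorphism, $(\boldsymbol\omega,\nabla\boldsymbol\omega)$ is a basis of $H$. We take $(\omega,\eta)$ to be its fiber at $u_0$.

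Write $\nabla^j\boldsymbol\omega=A_j\boldsymbol\omega+B_j\nabla\boldsymbol\omega$ with $A_j,B_j\in W[[u]]$. By Taylor's formula, parallel transport carries the fiber of $\boldsymbol\omega$ at $u_0+v$ to $A(v)\omega+B(v)\eta$, where
\[ A(v)=1+\sum_{j\geq2}A_j(u_0)\frac{v^j}{j!},\qquad B(v)=v+\sum_{j\geq2}B_j(u_0)\frac{v^j}{j!}. \]
The quotient $t=B/A$ is a coordinate of the period map of Gross and Hopkins \cite{GH}. We need only a weak form of its local invertibility. The point is that the inequality $\rho>\rho_0$ below is strict.

\begin{lemma}\label{lem:period}
There is $\rho\in p^{\Q}$ with $\rho_0<\rho<1$ such that $A$ converges and is invertible on the disc $|v|\leq\rho$, and $v\mapsto t$ is an analytic automorphism of this disc.
\end{lemma}
\begin{proof}
Since $(d/du)^p\equiv0\bmod p$, the operator $\nabla^p$ on $H/pH$ is the $p$-curvature. It maps $H/pH$ into the line of the conjugate filtration, and it kills that line (Katz \cite[\S5]{Ka70}). This has two consequences.

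First, $\nabla^{2p}H\subset pH$. So $A_j$ and $B_j$ are divisible by $p^{\lfloor j/2p\rfloor}$, and $A$ and $B$ converge on a disc of radius greater than $\rho_0$.

Second, the Hasse invariant of $\bar E$ vanishes, so the conjugate line equals the Hodge line at the closed point. Therefore $|B_j(u_0)|<1$ for all $j\geq p$.

On $|v|\leq\rho_0$ the supremum norm of $v^j/j!$ is $\rho_0^{\sigma(j)}$, where $\sigma(j)$ is the sum of the digits of $j$ in base $p$. For $2\leq j<p$ we have $\sigma(j)\geq2$. Thus the supremum norms on $|v|\leq\rho$ satisfy
\[ \|A-1\|<1,\qquad\|B-v\|<\rho \]
for $\rho=\rho_0$. By continuity, the same holds for $\rho$ slightly larger. For such $\rho$ we get $\|t-v\|<\rho$, which proves the lemma.
\end{proof}

\subsection{Interpolation of Taylor coefficients}

\begin{proposition}\label{prop:taylor}
Let $f$ be a modular form of weight $k\geq1$ and level $\Gamma(N)$ with $p\nmid N$, holomorphic on the upper half plane and meromorphic at the cusps. Let $x$ be a point whose lattice $L\subset M$ satisfies $L\otimes\Z_p=R\otimes\Z_p$. Then $m\mapsto\gamma^{-m}c_m(f,x)$ is piecewise analytic.
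\end{proposition}
\begin{proof}
We may assume $N\geq3$. The form $f$ defines an algebraic section $f\cdot(dz)^k$ of the $k$-th power of the Hodge bundle on the affine modular curve $Y(N)_{/\C}$. This section is a linear combination of sections defined over $\Z[1/N]$. The level structure of $x$ extends uniquely over $W[[u]]$. So our section equals $G_0(u)\boldsymbol\omega^k$ with $G_0\in W[[u]]\otimes_W\C_p$, and $G_0$ converges for $|u|<1$. After parallel transport to $x$ it becomes
\[ G_0(u_0+v)A(v)^k(\omega+t\eta)^k=G(t)\,(\omega+t\eta)^k. \]
By Lemma \ref{lem:period}, $G(t)=\sum_jG^{(j)}t^j$ converges for $|t|\leq\rho$.

We now compute the same transport over the complex numbers. The map $g_w$ is a diffeomorphism $\C/L\to\C/g_wL$, and it pulls $dz$ back to $dz-w\,d\bar z$. Both computations take place in the completed local ring of $Y(N)$ at $x$ over $\C=\C_p$, where parallel transport is unique. Hence $dz-w\,d\bar z$ and $\omega+t\eta$ span the same line, and
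\[ f(g_wx)\,(dz-w\,d\bar z)^k=G(t)\,(\omega+t\eta)^k. \]
Put $y=w\lambda'/\lambda$. By Lemma \ref{lem:lines}, $dz-w\,d\bar z=\lambda\bigl((1-y)\omega-\varepsilon y\eta\bigr)$. Therefore $t=-\varepsilon y/(1-y)$, and as formal power series
\[ f(g_wx)=\lambda^{-k}(1-y)^{-k}\,G\Bigl(\frac{-\varepsilon y}{1-y}\Bigr). \]
The coefficient of $y^m$ in $y^j(1-y)^{-j-k}$ is $\binom{m+k-1}{j+k-1}$ for all $m,j\geq0$. We obtain
\begin{equation}\label{eq:mahler}
c_m(f,x)=\lambda^{-k}\Bigl(\frac{\lambda'}{\lambda}\Bigr)^m\sum_{j\geq0}G^{(j)}(-\varepsilon)^j\binom{m+k-1}{j+k-1}.
\end{equation}
By \eqref{eq:close}, $|G^{(j)}\varepsilon^j|\leq C(\rho_0/\rho)^j$. The sum in \eqref{eq:mahler} is thus piecewise analytic by (A2). Since $|\lambda'/\lambda|=|\gamma|$, we conclude by (A1).
\end{proof}

Together with (A4) and \eqref{eq:maass}, this gives the following.

\begin{corollary}\label{cor:sml}
For $f$ and $x$ as in Proposition \ref{prop:taylor}, the set of $m\geq0$ with $\delta_k^mf(x)=0$ is the union of a finite set and finitely many residue classes.\qed
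\end{corollary}

\begin{corollary}\label{cor:analytic}
Let $f$ be a newform of weight $k$, and let $\chi\in\mathfrak{X}$ have type at least $k/2$. Then $n\mapsto\gamma^{-en}T(f,\chi\varphi^n)$ is piecewise analytic.
\end{corollary}
\begin{proof}
By (Heeg), $p\nmid N$. Choose the representatives $\fa$ prime to $p$. Then $|\varphi(\fa)|=1$, and we apply Proposition \ref{prop:taylor} and (A1) to each term.
\end{proof}

\section{Non-vanishing of toric periods}\label{sec:nonvan}

We follow the pattern of Vatsal \cite{Va} and Hida \cite{Hi}. Incommensurable translates of $f$ are separated by a rigidity theorem, and the terms coming from ramified ideals are treated by Fourier expansion. Let $\mathcal{G}\cong\mathrm{SL}_2(\RR)$ be the group of $\RR$-linear automorphisms of $\C$ of determinant $1$.

\begin{lemma}\label{lem:ratner}
Let $\lambda_1,\dots,\lambda_s\in\C^\times$ be distinct modulo $\RR^\times M^\times$. Let $F_i$ be a continuous function on $\mathcal{G}/\Gamma_i$, where $\Gamma_i$ has finite index in the stabilizer of $\lambda_iR$. If $\sum_iF_i=0$ on $\mathcal{G}$, then each $F_i$ is constant.
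\end{lemma}
\begin{proof}
Suppose $\Gamma_i\cap\Gamma_j$ is a lattice. Then $\Gamma_i$ and $\Gamma_j$ span the same $\Q$-algebra, so $\lambda_i/\lambda_j$ normalizes $\mathrm{End}_\Q(M)$. By Skolem--Noether it is a real multiple of an element of $\mathrm{End}_\Q(M)$. Evaluating at $1$ shows that it lies in $\RR^\times M^\times$. Hence $i=j$.

By Ratner's theorem \cite{Ra}, the closure of the diagonal image of $\mathcal{G}$ in $\prod\mathcal{G}/\Gamma_i$ is the image of a closed connected subgroup $\mathcal{H}$ which contains the diagonal and in which $\mathcal{H}\cap\prod\Gamma_i$ is a lattice. The Lie algebra of $\mathcal{H}$ is $\mathfrak{sl}_2\otimes V$ for a unital subalgebra $V$ of $\RR^s$. So $\mathcal{H}$ is the product of the diagonals attached to a partition of $\{1,\dots,s\}$. If $i$ and $j$ lie in one block, then $\Gamma_i\cap\Gamma_j$ is a lattice. The blocks are therefore singletons, and the image of $\mathcal{G}$ is dense. Thus $\sum F_i(g_i)=0$ for independent $g_1,\dots,g_s$.
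\end{proof}

\begin{proposition}\label{prop:nonvan}
For every newform $f$ and every $\chi\in\mathfrak{X}$, we have $T(f,\chi\varphi^n)\neq0$ for all large $n$.
\end{proposition}
\begin{proof}
After multiplying $\chi$ by a power of $\varphi$, we may assume that its type lies in $[k/2,k/2+e)$. Suppose there are infinitely many zeros. By Corollary \ref{cor:analytic} and (A4), there are an even $h$ and $0\leq n_0<h$ such that, with $\chi_0=\chi\varphi^{n_0}$ and $\psi=\varphi^h$,
\[ T(f,\chi_0\psi^j)=0\quad\text{for all }j\geq0. \]
The type of $\chi_0$ is $k/2+m_0$ with $0\leq m_0<eh$.

Let $\Lambda(\fa)$ be the set of the $2eh$ complex numbers $\lambda$ with $\lambda\bar\lambda\,\Nm(\fa)=1$ and $(\bar\lambda/\lambda)^{eh}=\psi(\fa)$. Define
\[ F(g)=\sum_\fa\sum_{\lambda\in\Lambda(\fa)}\chi_0(\fa)\,(\lambda/\bar\lambda)^{k/2+m_0}f(g\lambda\,x(\fa)). \]
By \eqref{eq:homog}, the coefficient of $w^m$ in $F(g_w)$ is
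\[ \sum_\fa\chi_0(\fa)\Nm(\fa)^{k/2}c_m(f,x(\fa))\sum_{\lambda\in\Lambda(\fa)}(\bar\lambda/\lambda)^{m-m_0}. \]
This equals $2eh\,T(f,\chi_0\psi^j)$ if $m=m_0+jeh$ with $j\geq0$, and it is zero otherwise. Hence $F=0$.

Let $F_1$ be the sum of the terms with $\lambda\in\RR^\times M^\times$. By Lemma \ref{lem:ratner}, $F_1$ is constant on $\mathcal{G}$. It is homogeneous of degree $-k\neq0$ under $\C^\times$, which contains the rotations, so $F_1=0$.

The term indexed by $(\fa,\lambda)$ is unchanged under $(\fa,\lambda)\mapsto(\alpha\fa,\lambda/\alpha)$ for $\alpha\in M^\times$, and each orbit occurs $|R^\times|$ times in $F$. An orbit contributing to $F_1$ has a representative with $\lambda$ real, and then $\psi(\fa)=1$. Writing a power of $\fa$ as $\alpha R$, we see that $\alpha/\bar\alpha$ is a root of unity, so $\fa=\bar\fa$. The orbit therefore has a unique representative $(\fd,d^{-1/2})$, where $d=\Nm(\fd)$ and $\fd$ divides the product $\fd_0$ of the ramified primes. Every such $\fd$ occurs, since $\varphi(\fd)=\pm1$ and $h$ is even. Thus
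\[ \sum_{\fd\mid\fd_0}\chi_0(\fd)\,d^{k/2}f(g\,x(\fd))=0 \]
for every orientation preserving $g$.

The ring $R/\fd_0\bar\fN$ is a quotient of $\Z$. So we can choose $\vartheta\in\fd_0\bar\fN$ with $R=\Z+\Z\vartheta$ and $\operatorname{Im}\vartheta<0$. Then $\fd=\Z d+\Z\vartheta$ and $\fN^{-1}\fd=\Z d+\Z\vartheta/N$. Taking $g$ with $g(\vartheta)=1$ and $g(1)=\tau$, we get
\[ \sum_{\fd\mid\fd_0}\chi_0(\fd)\,d^{k/2}f(d\tau)=0. \]
This is absurd, because the coefficient of $e^{2\pi i\tau}$ on the left is $1$.
\end{proof}

\section{Measures at split primes}\label{sec:split}

\subsection{Kummer congruences}
Let $f$ be a newform and let $q=\fq\bar\fq$ be a split prime with $q\nmid2N$. Identify $\C$ with $\C_q$ by an isomorphism inducing $\fq$. We need the following result on Serre--Tate expansions (\cite[\S5.2 and \S8]{Br}; see also \cite[\S5.2]{BDP} and \cite[Theorem 2.6.7]{Ka78}). There is a period $\Omega_q\in\C_q^\times$, independent of $f$, with this property. For every $\fa$ prime to $q$ there is a bounded measure $\mu_\fa$ on $\Z_q^\times$ such that, for all $m\geq0$,
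\begin{equation}\label{eq:moment}
\Omega_q^{k+2m}\int_{\Z_q^\times}z^m\,d\mu_\fa=\delta_k^mf(x(\fa))-a(q,f)q^m\,\delta_k^mf(x(\bar\fq\fa))+q^{k+2m-1}\,\delta_k^mf(x(\bar\fq^2\fa)).
\end{equation}
The power series of $\mu_\fa$ is the Serre--Tate expansion at $x(\fa)$ of $\sum_{q\nmid j}a(j,f)e^{2\pi ij\tau}$. Put
\[ E_{f,\chi}(Y)=1-a(q,f)q^{-k/2}\chi(\fq)Y+q^{-1}\chi(\fq)^2Y^2,\qquad\beta=\bigl(-4\pi\,\vol(R)\,\Omega_q^2\bigr)^e. \]

\begin{lemma}\label{lem:kummer}
Let $\chi$ have type $k/2+m_0$ with $m_0\geq0$. The sequence
\[ S(n)=\beta^{-n}\,E_{f,\chi}(\varphi(\fq)^n)\,(m_0+en)!\;T(f,\chi\varphi^n) \]
satisfies $S(n+j!)\to S(n)$ in $\C_q$ as $j\to\infty$.
\end{lemma}
\begin{proof}
Let $m=m_0+en$. Multiply \eqref{eq:moment} by $\chi\varphi^n(\fa)\Nm(\fa)^{k/2+m}$ and sum over the ideal classes. In the last two sums on the right, replace $\bar\fq\fa$ and $\bar\fq^2\fa$ by $\fa$. Using \eqref{eq:maass} and $\chi(\bar\fq)=\chi(\fq)^{-1}$, we find that $S(n)$ is a constant multiple of
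\[ \sum_\fa\chi(\fa)\Nm(\fa)^{k/2+m_0}\bigl(\varphi(\fa)\Nm(\fa)^e\bigr)^n\int_{\Z_q^\times}z^{m_0+en}\,d\mu_\fa. \]
The numbers $\varphi(\fa)\Nm(\fa)^e$ are units, and $\alpha^{j!}\to1$ for every unit $\alpha$ of $\C_q$. This convergence is uniform on $\Z_q^\times$, and the lemma follows.
\end{proof}

\subsection{Independence of Euler factors}
From now on $(f_1,\chi_1),\dots,(f_r,\chi_r)$ are distinct pairs, and $k_i$ is the weight of $f_i$.

\begin{lemma}\label{lem:euler}
Let $\nu_1,\dots,\nu_r$ be integers, not all zero. There are infinitely many split primes $\fq$ with
\[ \sum_i\nu_i\,a(q,f_i)\,q^{-k_i/2}\chi_i(\fq)\neq0. \]
\end{lemma}
\begin{proof}
Each $\pi_{f_i}$ is unramified at the primes dividing $D$. So it is not isomorphic to its twist by the quadratic character of $M$, and $\Pi_i=\hat\pi_{f_i}\otimes\chi_i$ is cuspidal \cite{La}.

Suppose $\Pi_i\cong\Pi_j$. Comparing central characters gives $(\chi_i/\chi_j)^2=1$. Hence $\chi_i/\chi_j$ is the genus character attached to a factorization $D=D_1D_2$ into discriminants. By the description of the fibers of base change \cite{La}, $\pi_{f_j}$ is the twist of $\pi_{f_i}$ by the quadratic character of discriminant $D_1$ or $D_2$. Both representations are unramified at the primes dividing $D$, so that discriminant is $1$. Then $\chi_i=\chi_j$ and $f_i=f_j$, that is, $i=j$.

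Let $t_i(\fq)$ be the normalized Hecke eigenvalue of $\Pi_i$. It is bounded, and at a split prime not dividing the level it equals $a(q,f_i)q^{(1-k_i)/2}\chi_i(\fq)$. The function $L(s,\Pi_i\times\widetilde\Pi_j)$ has a simple pole at $s=1$ if $i=j$, and it is finite and non-zero there otherwise \cite{JS}, \cite{Sh}. Consequently
\[ \sum_\fq\Bigl|\sum_i\nu_it_i(\fq)\Bigr|^2\Nm(\fq)^{-s}=\Bigl(\sum_i\nu_i^2\Bigr)\log\frac1{s-1}+O(1)\qquad(s\to1^+). \]
The non-split primes contribute $O(1)$ to this sum.
\end{proof}

\subsection{Relations along a progression}
Assume that $\chi_i$ has type $k_i/2+m_i$ with $m_i\geq0$, and put $L_i(n)=L(\frac12,f_i,\chi_i\varphi^n)$. A \emph{progression} is a set $\{n_0+hj:j\geq0\}$ with $n_0\geq0$ and $h\geq1$.

\begin{proposition}\label{prop:dense}
No non-zero $P\in\C[X_0,\dots,X_r]$ vanishes at $(n,L_1(n),\dots,L_r(n))$ for all $n$ in a progression.
\end{proposition}
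\begin{proof}
Suppose there is such a $P$. We may assume that $h$ is even, so that the $C_{f_i}(\chi_i\varphi^n)$ are constant on the progression. Put
\[ V_i(n)=T(f_i,\chi_i\varphi^n)\,T'(f_i,\chi_i\varphi^n). \]
By Lemma \ref{lem:wald}, there is a non-zero polynomial $Q$ with $Q(n,V_1(n),\dots,V_r(n))=0$ on the progression.

We first make the relation homogeneous. Let $Q_d$ be the non-zero homogeneous component of $Q$ of least degree $d$ in the last $r$ variables. By \eqref{eq:iota}, choose $\iota:\C\cong\C_p$ with $|\gamma|<1$. The sequences $\gamma^{-2en}V_i(n)$ are piecewise analytic by Corollary \ref{cor:analytic}, and hence bounded. So the piecewise analytic sequence $\gamma^{-2edn}Q_d(n,V_1(n),\dots,V_r(n))$ tends to $0$ along the progression. By (A3) it vanishes there.

Now put $U_i(n)=(m_i+en)!^2\,V_i(n)$. Each quotient $(m_i+en)!/(en)!$ is a non-zero polynomial in $n$. Since $Q_d$ is homogeneous, it gives a relation
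\begin{equation}\label{eq:rel}
\sum_{\mu\in J}b_\mu(n)\,U(n)^\mu=0.
\end{equation}
Here $J$ is a non-empty set of multi-indices of total degree $d$, and the $b_\mu$ are non-zero polynomials.

Let $\mathcal{B}$ be the ring of finite sums of sequences $b(n)\alpha^n$ with $b\in\C[X]$ and $\alpha\in\bar\Q^\times$. Call a relation \eqref{eq:rel} on a progression \emph{proper} if $J\neq\emptyset$ and all the $b_\mu$ lie in $\mathcal{B}$ and vanish nowhere on the progression. After discarding finitely many $n$, the relation just obtained is proper. Among all proper relations of degree $d$, on all progressions, choose one with $|J|$ minimal. By Proposition \ref{prop:nonvan}, $|J|\geq2$. Pick $\nu\neq\nu'$ in $J$.

Apply Lemma \ref{lem:euler} to $\nu-\nu'$. We choose $\fq$ so that, in addition, $q$ is odd and prime to the levels, and the finitely many bases $\alpha$ occurring in the $b_\mu$ are units at every place above $q$. Identify $\C$ with $\C_q$ as above. Then $b_\mu(n+j!)\to b_\mu(n)$ as $j\to\infty$. Put
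\[ Y_n=\varphi(\fq)^n,\qquad E^\mu(Y)=\prod_iE_{f_i,\chi_i}(Y)^{2\mu_i}. \]
If $\alpha$ generates a positive power of $\fq$, then $(\alpha/\bar\alpha)^e$ is the same power of $\varphi(\fq)$. Hence $Y_n\to0$ and $E^\mu(Y_n)\to1$ as $n\to\infty$. Lemma \ref{lem:kummer}, applied to $T$ and $T'$, now gives
\[ \lim_{j\to\infty}\beta^{-2d(n+j!)}\,U(n+j!)^\mu=\beta^{-2dn}\,E^\mu(Y_n)\,U(n)^\mu. \]
If $n$ lies in the progression, so does $n+j!$ for large $j$. Passing to the limit in \eqref{eq:rel}, we obtain a second relation
\[ \sum_{\mu\in J}b_\mu(n)\,E^\mu(Y_n)\,U(n)^\mu=0. \]
Subtracting $E^\nu(Y_n)$ times \eqref{eq:rel} gives
\[ \sum_{\mu\in J\setminus\{\nu\}}b_\mu(n)\bigl(E^\mu(Y_n)-E^\nu(Y_n)\bigr)\,U(n)^\mu=0. \]
The coefficients of this relation lie in $\mathcal{B}$. By the choice of $\fq$, the polynomial $E^{\nu'}-E^\nu$ has a non-zero linear term. Since the $Y_n$ are distinct, the coefficient of $U(n)^{\nu'}$ is non-zero for all large $n$ in the progression. By the Skolem--Mahler--Lech theorem \cite{Le}, we can pass to a smaller progression on which each coefficient vanishes either identically or nowhere. This yields a proper relation with fewer terms, a contradiction.
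\end{proof}

\section{Main theorem}\label{sec:main}

We collect the assumptions. The field $M$ is any imaginary quadratic field. The $f_i$ are normalized cuspidal newforms of even weights and trivial character, whose levels are products of primes split in $M$. The characters $\chi_i$ and $\varphi$ are unramified and anticyclotomic, and $\varphi$ has positive type.

\begin{main}
Suppose that the pairs $(f_1,\chi_1),\dots,(f_r,\chi_r)$ are distinct. For every $d\geq0$ there is a number $Z(d)$, depending only on $d$, $\varphi$ and these pairs, with the following property. For every non-zero $P\in\C[X_0,\dots,X_r]$ of degree at most $d$, the equation
\[ P\bigl(n,L(\tfrac12,f_1,\chi_1\varphi^n),\dots,L(\tfrac12,f_r,\chi_r\varphi^n)\bigr)=0 \]
has at most $Z(d)$ solutions in integers $n\geq0$.
\end{main}
\begin{proof}
Shifting $n$ discards a fixed number of values and preserves the degree of $P$. So we may assume that $\chi_i$ has type $k_i/2+m_i$ with $m_i\geq0$. Choose $p\mid D$ and, by \eqref{eq:iota}, an isomorphism $\iota:\C\cong\C_p$ with $|\gamma|=1$. Put
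\[ \Delta(n)=\prod_{i=1}^r\prod_{a=1}^{k_i-1}(m_i+en+a), \]
which is non-zero for $n\geq0$. By Lemma \ref{lem:wald}, Corollary \ref{cor:analytic} and (A1), the sequences $\Delta(n)L_i(n)$ are piecewise analytic. Let $h$ be a common modulus and fix $0\leq n_0<h$. For $\deg P\leq d$, there is an element $F_P\in\C_p\langle X\rangle$, depending linearly on $P$, with
\[ F_P(j)=\Delta(n)^d\,P(n,L_1(n),\dots,L_r(n))\qquad\text{for }n=n_0+hj,\ j\geq0. \]
By Proposition \ref{prop:dense}, $F_P\neq0$ when $P\neq0$.

The $F_P$ form a finite-dimensional space $\mathcal{V}$. It has a basis of elements of norm $1$ whose reductions are linearly independent. To construct one, take an element of norm $1$, choose an index at which its coefficient is a unit, and argue by induction on the subspace where that coefficient vanishes. The reduction of any element of $\mathcal{V}$ of norm $1$ is a linear combination of these finitely many polynomials, so it has bounded degree. By (A4), the number of zeros of $F_P$ in $\Z_p$ is bounded independently of $P\neq0$. Summing over the $h$ classes $n_0$ proves the theorem.
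\end{proof}

\begin{remark}\
\begin{itemize}
\item[(1)] Take $P=X_1-cX_2$. If two newforms $f$ and $g$ satisfy (Heeg) and $L(\frac12,f,\varphi^n)=c\,L(\frac12,g,\varphi^n)$ for infinitely many $n\geq0$, then $f=g$. If $f\neq g$, the ratio of their central values takes each value a bounded number of times.
\item[(2)] Take $P$ linear. Any $Z(1)+1$ of the vectors $(L_1(n),\dots,L_r(n))$, for distinct $n$, span $\C^r$. Taking all $P$, every infinite set of them is Zariski dense in $\C^r$.
\item[(3)] Take $f_i=f$ and $\chi_i=\varphi^{i-1}$. Any non-trivial algebraic difference equation with polynomial coefficients in $n$ is satisfied by the sequence $L(\frac12,f,\varphi^n)$ at only finitely many $n\geq0$.
\item[(4)] The restriction to $n\geq0$ reflects the symmetry $L(s,f,\chi)=L(s,f,\chi^{-1})$, which reduces negative $n$ to positive $n$. As in the theorem of Skolem, Mahler and Lech, the proof bounds the number of exceptional $n$ but not their size.
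\end{itemize}
\end{remark}

\end{document}
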